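\documentclass{article}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{question}[thm]{Question}
\newtheorem{observation}[thm]{Observation}

\def\Nat{{\mathbb{N}}}
\def\Real{{\mathbb{R}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{A solution to a problem of Erd\H{o}s, Hajnal and Szemer\'edi on almost bipartite graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Erd\H{o}s, Hajnal and Szemer\'edi asked whether a graph can have infinite
chromatic number if each of its $n$-vertex subgraphs can be made bipartite by
deleting at most $n^{\eps}$ edges. We show that it cannot: a bound of
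$O(n^\theta)$ edges, for any $\theta<1$, forces the chromatic number to be
finite. If the odd girth is large, then $\lfloor 1/(1-\theta)\rfloor+3$ colors
suffice, and this number is best possible for every $\theta\in(0,1)$.
We also construct graphs with Hall ratio arbitrarily close to $2$ and
arbitrarily large fractional chromatic number, which answers a question of Walczak.
\end{abstract}

\section{Introduction}
For a finite graph $H$, let $v(H)$ be its number of vertices, and let $\beta(H)$
be the least number of edges whose deletion makes $H$ bipartite. Given a function
$f:\Nat\to[0,\infty)$, we call a finite or infinite graph $G$
\emph{$f$-almost bipartite} if
\[\beta(H)\le f(v(H))\quad\mbox{ for every finite non-null }H\subseteq G.\]
The \emph{odd girth} of $G$ is the length of its shortest odd cycle, and is
infinite if $G$ is bipartite.

How large can the chromatic number of an almost bipartite graph be?
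In~1982, Erd\H{o}s, Hajnal and Szemer\'edi~\cite{bib:ehs} asked whether it can be
infinite when $f$ tends to infinity arbitrarily slowly. This became one of the
prize problems of Erd\H{o}s, and its quantitative form is recorded
in~\cite{bib:chung} as follows.
\begin{question}\label{q:ehs}
Is there an $f$-almost bipartite graph of infinite chromatic number with
$f(n)=o(n^\eps)$, or with $f(n)=o((\log n)^c)$?
\end{question}
R\"odl~\cite{bib:rodl} and Lov\'asz showed that the chromatic number can be
arbitrarily large when $f(n)=\eps n$. Examples of Gallai and Lov\'asz, reported
in~\cite{bib:ehs}, attain chromatic number $d+2$ with $f(n)=O(n^{1-1/d})$.
The case $f(n)=\sqrt n$ has been singled out as open~\cite{bib:bloom}.
In the other direction, we recall a report from 2026 of a computer-found proof
that some very slowly growing $f$ forces $3$-colorability (see~\cite{bib:bloom}).
We have not been able to consult that proof, and we do not use it.
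By Theorem~\ref{thm:lower} below, the conclusion $\chi\le3$ is already false for
$f$ of order $\log n$.

Our first result answers Question~\ref{q:ehs} in the negative, for every exponent
below one.

\begin{thm}\label{thm:upper}
Let $0<\theta<1$ and $d:=\lfloor 1/(1-\theta)\rfloor$. For every $C>0$ there is
$g$ such that every $Cn^\theta$-almost bipartite graph of odd girth greater than
$g$ is $(d+3)$-colorable.
\end{thm}

Some assumption on the odd girth is needed for a bound independent of $C$, since
every complete graph is $Cn^\theta$-almost bipartite when $C$ is large enough.
The next theorem gains one color over the examples of Gallai and Lov\'asz.

\begin{thm}\label{thm:lower}
For every integer $d\ge1$ there is $C_d$ such that for every $g$ there is a finite
$f$-almost bipartite graph $G$ with odd girth greater than $g$ and $\chi(G)\ge d+3$, where
\[
f(n)=C_1\log_2 n\ \text{ if } d=1,\qquad\text{and}\qquad f(n)=C_d\,n^{1-1/d}\ \text{ if } d\ge2.
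\]
\end{thm}

In Theorem~\ref{thm:upper} we have $1-1/d\le\theta$, so the number $d+3$ cannot be
lowered for any $\theta\in(0,1)$. For instance, among graphs of large odd girth, the
largest possible chromatic number is exactly four for $f(n)=(\log n)^2$ and for
$f(n)=n^{0.49}$. It is exactly five for $f(n)=C\sqrt n$ with $C$ large.
The two theorems also locate the threshold for infinite chromatic number at $n^{1-o(1)}$.

\begin{cor}\label{cor:threshold}
Let $f:\Nat\to[0,\infty)$.
\begin{enumerate}[(a)]
\item If $f(n)=O(n^\theta)$ for some $\theta<1$, then there is a finite bound on the
chromatic number of all $f$-almost bipartite graphs.
\item If $f(n)/n^\theta\to\infty$ for every $\theta<1$, then some $f$-almost
bipartite graph has infinite chromatic number.
\end{enumerate}
\end{cor}

Theorem~\ref{thm:hall} below relies on the separation of scales that Blumenthal, Lidick\'y, Martin,
Norin, Pfender and Volec~\cite{bib:blmnpv} used to refute a conjecture of Harris.
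They combine pieces of very different orders. A given subgraph is then too small to
see any complexity in the larger pieces, and so large that the smaller pieces are
negligible. A similar dichotomy produces the extra color in Theorem~\ref{thm:lower}.
For Theorem~\ref{thm:upper} we split an arbitrary almost
bipartite graph into scales, and show that putting them back together costs only
one color.

The idea of Blumenthal et al.\ settles a question about deleting vertices. The \emph{Hall ratio}
$\rho(G)$ is the largest ratio $v(H)/\alpha(H)$ of a non-null subgraph $H$, where
$\alpha$ denotes the independence number. Dvo\v{r}\'ak, Ossona de Mendez and
Wu~\cite{bib:dow} found graphs with $\rho\le18$ and arbitrarily large fractional
chromatic number $\chi_f$, and Steiner~\cite{bib:steiner} lowered $18$ to $4+\eps$.
As reported in~\cite{bib:steiner}, Rigaud and Walczak reached $3$; Davies, Hatzel and
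Yepremyan reached a constant below $3$; and Walczak asked whether $2+\eps$ is possible.

\begin{thm}\label{thm:hall}
For every $\eps\in(0,1)$ and $K\ge1$ there is a finite graph $G$ with $\chi_f(G)\ge K$
in which every $n$-vertex subgraph can be made bipartite by deleting at most
$\eps n$ vertices. In particular, $\rho(G)\le 2/(1-\eps)$.
\end{thm}

Section~\ref{sec:def} collects the tools we need. The three theorems and the
corollary are proved in Section~\ref{sec:results}, and Section~\ref{sec:outro}
lists some questions that remain.

\section{Definitions and preliminaries}\label{sec:def}
For $U\subseteq V(G)$, we write $N[U]$ for the set consisting of $U$ and all
neighbors of its vertices. The distance to the empty set is infinite.
The fractional chromatic number $\chi_f(G)$ of a finite graph is the maximum, over
all non-negative vertex weightings that are not identically zero, of the total
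weight divided by the largest weight of an independent set.

We use three classical theorems.
\begin{itemize}
\item (de Bruijn and Erd\H{o}s~\cite{bib:dbe}) For $k\in\Nat$, a graph is
$k$-colorable if all its finite subgraphs are.
\item (Lyusternik and Shnirel'man, see~\cite{bib:matousek}) If the sphere $S^m$ is
covered by $m+1$ closed sets, then one of them contains two antipodal points.
\item (Erd\H{o}s~\cite{bib:erdos}) For all $g$ and $\delta>0$, there is a non-null
finite graph $\Gamma$ with no cycle of length at most $g$ and with
$\alpha(\Gamma)\le\delta\, v(\Gamma)$.
\end{itemize}

\subsection{Odd cycles and bipartite sets}

\begin{observation}\label{obs:ball}
If a graph has no odd cycle of length at most $2r+1$, then every ball of radius $r$
in it induces a bipartite graph.
\end{observation}
\begin{proof}
Color the ball by the parity of the distance from its center. A monochromatic edge
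would give an odd closed walk of length at most $2r+1$, and such a walk contains an
odd cycle.
\end{proof}

The hypothesis of Theorem~\ref{thm:upper} is used only through the following lemma.

\begin{lemma}\label{lem:hit}
Let $G$ be $Cn^\theta$-almost bipartite, where $0<\theta<1$, and let $A:=1/(1-\theta)$.
For every $L\ge1$ there is a set $F$ of edges, with at most $(CL)^A$ ends in total,
such that $G-F$ has no odd cycle of length at most $L$.
\end{lemma}
\begin{proof}
Consider $t\ge1$ edge-disjoint odd cycles of length at most $L$. Their union $H$
has $\beta(H)\ge t$ and $v(H)\le tL$. Hence $t\le C(tL)^\theta$, which gives
$tL\le(CL)^A$. So a maximal family of such cycles is finite and covers at most
$(CL)^A$ vertices. Let $F$ consist of the edges of these cycles.
\end{proof}

A cover by $m$ bipartite sets gives a coloring with $2m$ colors. With a little more
room, $m+1$ colors suffice. A saving of this kind appears in the work of Kierstead,
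Szemer\'edi and Trotter~\cite{bib:kst}.

\begin{lemma}\label{lem:cover}
If $V(G)=U_1\cup\dots\cup U_m$ and each $G[N[U_i]]$ is bipartite, then $\chi(G)\le m+1$.
\end{lemma}
\begin{proof}
Let $P_i$ be one side of a bipartition of $G[N[U_i]]$. Every edge $uv$ has $u\in U_i$
for some $i$. It then lies in $G[N[U_i]]$, so it has an end in $P_i$. Thus
$P_1,\dots,P_m$ and the complement of their union are $m+1$ independent sets covering $V(G)$.
\end{proof}

\subsection{Random clusters}
The next lemma is a version of the decomposition of Linial and Saks~\cite{bib:ls}.
We include its short proof.

\begin{lemma}\label{lem:clusters}
Let $S$ be a set of at most $N$ vertices of a graph $\Gamma$, where $N\ge1$.
Let $0<p<1$, let $\Delta$ be a positive integer, and put
$R:=\Delta\lceil p^{-1}\ln(N/p)\rceil$. There is a random family of subsets of $S$,
called clusters, such that
\begin{enumerate}[(A)]
\item each cluster lies in a ball of radius $R$ in $\Gamma$,
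\item distinct clusters are at distance greater than $\Delta$ in $\Gamma$, and
\item each vertex of $S$ belongs to a cluster with probability at least $1-2p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Enumerate $S$ as $s_1,s_2,\dots$, and take independent integer random variables $X_i\ge0$
with $\Pr[X_i\ge x]=(1-p)^x$ for $x=0,1,\dots$. For $t\in S$, let $i$ be the first
index with $\dist(t,s_i)\le(X_i+1)\Delta$; it exists because $t\in S$. Put $t$ into
the $i$-th cluster if $\dist(t,s_i)\le X_i\Delta$, and discard $t$ otherwise.

Given the index $i$, all that is known about $X_i$ is that $X_i\ge y-1$, where
$y:=\lceil\dist(t,s_i)/\Delta\rceil$. So $X_i\ge y$ holds with conditional
probability at least $1-p$, and in that case $t$ is not discarded.
A vertex $t'$ of a later cluster has $\dist(t',s_i)>(X_i+1)\Delta$, which gives~(B).

The probability that some $X_i$ is at least $R/\Delta$ is at most
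$N(1-p)^{R/\Delta}\le p$. When this happens, we replace the family by the empty one.
Now (A) and (C) hold as well.
\end{proof}

\section{Coloring almost bipartite graphs}\label{sec:results}

We begin with the upper bound. We give each vertex a height, in such a way that the
part of the graph near height $m$ has odd girth at least of order $2^m$ and is covered
by few small balls. We then cluster these balls in several staggered rounds, in the
manner of the usual brick covers from dimension theory.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We may assume that $C\ge1$. Let $A:=1/(1-\theta)$ and $k:=d+1$, so that $A<k$.
Let $g:=2^{j_0}$, where the integer $j_0$ is sufficiently large in terms of $\theta$ and $C$.
Implicit constants in this proof depend only on $\theta$ and $C$.

Let $G$ be a $Cn^\theta$-almost bipartite graph of odd girth greater than $g$.
By the theorem of de Bruijn and Erd\H{o}s, we may assume that $G$ is finite. We may
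also assume that it is connected and not bipartite.

Apply Lemma~\ref{lem:hit} with $L=2^j$ for each $j>j_0$, and take cumulative unions.
This gives edge sets $F_0\subseteq F_1\subseteq\dots$, with $F_j=\emptyset$ for
$j\le j_0$, such that $G_j:=G-F_j$ has no odd cycle of length at most $2^j$.
The set $T_j$ of ends of the edges in $F_j$ satisfies
\[
|T_j|\le\sum_{i\le j}(C2^i)^A\le N_j,\qquad\text{where } N_j:=2(C2^j)^A.
\]
Define the \emph{height} of a vertex $v$ by
\[
h(v):=\min_{j\ge0}\big(j+\dist_G(v,T_j)\big).
\]
Since $T_j\neq\emptyset$ for large $j$, all heights are finite, and they exceed $j_0$.

\begin{claim}\label{cl:height}
The heights have the following properties.
\begin{enumerate}[(i)]
\item The heights of adjacent vertices differ by at most one.
\item Both ends of an edge of $F_j$ have height at most $j$.
\item A vertex of height $m$ is joined to $T_m$ by a path of length at most $m$ in $G_m$.
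\end{enumerate}
\end{claim}
\begin{proof}
Properties (i) and (ii) follow from the definition. If $h(v)=m$, then
$\dist_G(v,T_j)=m-j$ for some $j\le m$, and so $\dist_G(v,T_m)\le m$. A shortest path
from $v$ to $T_m$ has only its last vertex in $T_m$. Hence it uses no edge of $F_m$.
\end{proof}

For each vertex $v$, fix a path as in (iii), and call its end in $T_{h(v)}$ the
\emph{root} of $v$. A \emph{cell} is a maximal non-empty set of vertices with the same
height and the same root. The cells partition $V(G)$, and at most $N_m$ of them have
height $m$. For an integer $a$, let
\[W_a:=\{v: a\le h(v)<a+3k\}.\]

\begin{claim}\label{cl:block}
If $W_a\ne\emptyset$, then there is a random set $U_a\subseteq W_a$ such that
$G[N[U_a]]$ is always bipartite, and each cell in $W_a$ is contained in $U_a$ with
probability at least $1-2a^32^{-a}$.
\end{claim}
\begin{proof}
We have $a>j_0-3k$, so $a$ is large. Let $b:=a+3k$, and apply Lemma~\ref{lem:clusters} with
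\[
\Gamma:=G_{a-2},\quad S:=T_b,\quad N:=N_b,\quad p:=a^32^{-a},\quad \Delta:=2b+1.
\]
Here $\Delta=O(a)$ and $\ln(N/p)=O(a)$, so $R=O(2^a/a)$. Therefore
\begin{equation}\label{eq:radius}
2(R+b)+1\le2^{a-2}.
\end{equation}
Let $U_a$ be the union of those cells in $W_a$ whose roots belong to clusters.
The probability bound follows from~(C).

By (i), every vertex of $N[U_a]$ has height at least $a-1$. So $G[N[U_a]]$ is a
subgraph of $\Gamma$ by (ii). As $G_m\subseteq\Gamma$ for $m\ge a$, property (iii)
shows that every vertex of $N[U_a]$ is within distance $b$ of a cluster in $\Gamma$.
By~(B), this cluster is unique, and it is the same for adjacent vertices of $N[U_a]$.
Hence each component of $G[N[U_a]]$ lies in a ball of radius $R+b$ in $\Gamma$.
It is bipartite by~\eqref{eq:radius} and Observation~\ref{obs:ball}.
\end{proof}

Choose the sets $U_a$ independently for all multiples $a$ of $3$, with
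$U_a:=\emptyset$ when $W_a=\emptyset$. For $i\in\{0,\dots,k\}$, let $U^i$ be the union
of the sets $U_a$ with $a\equiv3i\pmod{3k+3}$.

The heights in $N[U_a]$ lie between $a-1$ and $a+3k$, while those in $N[U_{a+3k+3}]$ are at
least $a+3k+2$. By (i), the sets $N[U_a]$ that make up $N[U^i]$ are therefore
disjoint and have no edges between them. So $G[N[U^i]]$ is bipartite for every $i$.

A cell of height $m$ lies in $W_a$ for exactly $k$ multiples $a$ of $3$, namely those
with $m-3k<a\le m$. By independence, the expected number of cells contained in none of
the sets $U_a$ is at most
\[
\sum_{m>j_0}2(C2^m)^A\cdot\left(2m^32^{3k-m}\right)^k
=O\Big(\sum_{m>j_0}m^{3k}\,2^{-(k-A)m}\Big).
\]
Since $A<k$ and $j_0$ is large, this is less than one. Thus for some outcome the
$k+1$ sets $U^0,\dots,U^k$ cover $V(G)$, and Lemma~\ref{lem:cover} gives
$\chi(G)\le k+2=d+3$.
\end{proof}

\subsection{A matching construction}

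Our graph is a cone over a finite Borsuk graph. It differs from the generalized
Mycielski construction of Stiebitz (see~\cite{bib:gjs,bib:ms}) in that each level is
twice as fine as the previous one. We make the cone so long that a small subgraph
cannot reach both of its ends, while for a large subgraph the whole base is negligible.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We may assume that $g\ge1$. Implicit constants in this proof depend only on $d$, and
$|\cdot|$ denotes the Euclidean norm. For $i\ge0$, let $\eps_i:=2^{-i}/(2g)$, and let $X_i$
be a maximal subset of the unit sphere $S^d\subseteq\Real^{d+1}$ with pairwise distances at least $\eps_i$.
For $x\in S^d$, fix a point $\pi_i(x)\in X_i$ with $|x-\pi_i(x)|\le\eps_i$.
Comparing volumes shows that $|X_i|=O(\eps_i^{-d})$, and that any ball of radius
$6\eps_i$ contains $O(1)$ points of $X_i$.

Let $D$ be an odd integer with $D\ge g$ and $\log_2D\ge|X_0|^2$.
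The vertices of $G$ are the pairs $(x,i)$ with $0\le i\le D$ and $x\in X_i$, and one
more vertex $z$. We say that $(x,i)$ has \emph{level} $i$ and that $z$ has level $D+1$.
The edges of $G$ join
\begin{itemize}
\item $(x,0)$ to $(y,0)$ whenever $|x+y|\le3\eps_0$,
\item $(x,i)$ to $(y,i+1)$ whenever $0\le i<D$ and $|x+y|\le3\eps_i$, and
\item $z$ to every vertex of level $D$.
\end{itemize}
There are no loops, as $3\eps_0<2$. We call the edges of the first kind \emph{base edges}.
All other edges join levels of different parity, so every odd cycle contains a base edge.

\begin{claim}
The odd girth of $G$ is greater than $g$.
\end{claim}
\begin{proof}
An odd cycle through $z$ visits level $0$, so it is longer than $2D$. Suppose that an odd
cycle avoids $z$, and let $x_1,\dots,x_\ell$ be the points of $S^d$ along it. Then
\[2x_1=(x_1+x_2)-(x_2+x_3)+\dots+(x_\ell+x_1).\]
Hence $2\le3\eps_0\ell$, and so $\ell\ge4g/3$.
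\end{proof}

\begin{claim}
Every $n$-vertex subgraph $H$ of $G$ has $\beta(H)=O(n^{1-1/d})$ if $d\ge2$, and
$\beta(H)=O(\log_2n)$ if $d=1$.
\end{claim}
\begin{proof}
We may assume that $n\ge3$. Suppose first that $n\ge D$. Deleting the base edges shows that
$\beta(H)\le|X_0|^2\le\log_2n$, which suffices for every $d$.

Now let $n<D$. If $z\in V(H)$, then its component in $H$ does not reach level $0$ and is
therefore bipartite. So we may assume that $z\notin V(H)$.
Choose $u\in S^d$ uniformly at random, and color each vertex $(x,i)$ by the sign of
$\langle u,x\rangle$. An edge with points $x$ and $y$ is monochromatic when the
hyperplane $u^\perp$ separates $x$ from $-y$. The probability of this is the angle between $x$
and $-y$ divided by $\pi$, which is at most $|x+y|/2$.

Let $n_i$ be the number of vertices of $H$ at level $i$. There are $O(n_i)$ edges of $H$
whose lower end has level $i$, and each is monochromatic with probability at most
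$2\eps_i$. So $\beta(H)=O(\sum_i\eps_in_i)$. Since $n_i=O(\eps_i^{-d})$ and
$\sum_in_i\le n$, we have
\[
\sum_i\eps_in_i\le O\Big(\sum_{i:\,\eps_i\ge n^{-1/d}}\eps_i^{1-d}\Big)+n^{-1/d}\cdot n .
\]
For $d\ge2$, the inner sum is geometric and is at most $2n^{1-1/d}$.
For $d=1$, it has at most $\log_2n$ terms, each equal to one.
\end{proof}

\begin{claim}
$\chi(G)\ge d+3$.
\end{claim}
\begin{proof}
We construct a map $\varphi:S^{d+1}\to V(G)$ that sends nearly antipodal points to
adjacent vertices. For $s\le-1$, let $o(s)$ be the largest odd integer not exceeding $-s$. Put
\[
\lambda(s):=\begin{cases}
\min\{2\lfloor s/2\rfloor,\,D+1\} & \text{if } s\ge0,\\
0 & \text{if } -1<s<0,\\
\min\{o(s),\,D\} & \text{if } s\le-1.
\end{cases}
\]
We first check that if $|s+s'|<1$, then
\begin{enumerate}[(1)]
\item either $\lambda(s)=\lambda(s')=0$, or $|\lambda(s)-\lambda(s')|=1$, and
\item if neither value equals $D+1$, then $|s|,|s'|\le D+2$.
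\end{enumerate}
If $s,s'>-1$, then $s,s'<2$ and both values are $0$. Otherwise, say $s'\le-1$, and let
$o:=o(s')$. Then $o-1<s<o+3$, so $2\lfloor s/2\rfloor\in\{o-1,o+1\}$.
If $o>D$, then $\lambda(s')=D$ and $\lambda(s)=D+1$. If $o\le D$, then $\lambda(s')=o$,
$\lambda(s)=o\pm1$ and $|s'|<D+2$; moreover, $0<s<D+1$ unless $\lambda(s)=D+1$.
This proves (1) and (2).

Write $p\in S^{d+1}$ as $p=(\sqrt{1-\tau^2}\,x,\tau)$ with $x\in S^d$, choosing $x$
arbitrarily at the two poles. Let $s:=(D+3)\tau$, and define
\[
\varphi(p):=\begin{cases}
z & \text{if }\lambda(s)=D+1,\\
\big(\pi_{\lambda(s)}(x),\lambda(s)\big) & \text{otherwise.}
\end{cases}
\]
Suppose that $|p+p'|<\delta$, where $\delta>0$ is small enough in terms of $g$ and $D$.
Let $x',\tau',s'$ correspond to $p'$. Then $|s+s'|<1$. If one of $\varphi(p),\varphi(p')$ is $z$,
then the other has level $D$ by (1), so they are adjacent.

Otherwise, (2) gives $|\tau|,|\tau'|\le(D+2)/(D+3)$. On this part of the sphere the map
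$p\mapsto x$ is odd and uniformly continuous, so $|x+x'|\le\eps_D$. With
$i:=\min\{\lambda(s),\lambda(s')\}$, we obtain
\[\big|\pi_{\lambda(s)}(x)+\pi_{\lambda(s')}(x')\big|\le2\eps_i+\eps_D\le3\eps_i.\]
Together with (1), this shows that $\varphi(p)$ and $\varphi(p')$ are again adjacent.

A proper $(d+2)$-coloring of $G$ would pull back under $\varphi$ to a coloring of
$S^{d+1}$. Applying the theorem of Lyusternik and Shnirel'man to the closures of its
color classes gives points $p,p'$ of the same color with $|p+p'|<\delta$.
This is a contradiction.
\end{proof}

The three claims together prove the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
For (a), choose $\theta\in(0,1)$ and $C$ with $f(n)\le Cn^\theta$ for all $n\ge1$, and take
$d$ and $g$ from Theorem~\ref{thm:upper}. Let $G$ be $f$-almost bipartite.
By Lemma~\ref{lem:hit}, deleting at most $(Cg)^{1/(1-\theta)}$ vertices of $G$ leaves a graph of
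odd girth greater than $g$. Hence $\chi(G)\le d+3+(Cg)^{1/(1-\theta)}$.

For (b), choose for each $d\ge2$ a number $g_d$ such that $C_dn^{1-1/d}\le2^{-d}f(n)$ for all
$n\ge g_d$. Let $G^d$ be the graph given by Theorem~\ref{thm:lower} for $d$ and $g_d$, and
let $G$ be the disjoint union of these graphs. Its chromatic number is infinite.
If $H\subseteq G$ has $n$ vertices, then $H\cap G^d$ is bipartite when $n<g_d$, and
$\beta(H\cap G^d)\le2^{-d}f(n)$ when $n\ge g_d$. Summing over $d$ gives $\beta(H)\le f(n)$.
\end{proof}

\subsection{Hall ratio close to two}

Random graphs with layers of very different orders were used to bound the Hall ratio
in~\cite{bib:dow} and~\cite{bib:steiner}. Our modification is to join two layers only
when they are adjacent in a fixed graph of large girth.

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
Let $r:=\lceil4/\eps\rceil$, $\gamma:=1/r$ and $\delta:=1/(2K)$. Fix a graph $\Gamma$ on
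$\{1,\dots,k\}$ with no cycle of length at most $2r+1$ and with $\alpha(\Gamma)\le\delta k$.
Put $B:=2/\delta^2$ and $\eta_i:=(4r)^{i-k-1}$. All these parameters stay fixed while $N\to\infty$.

Take disjoint sets $V_1,\dots,V_k$ of sizes $n_i:=\lfloor N^{1-\eta_i}\rfloor$, and put
$n_{k+1}:=0$. For each edge $ij$ of $\Gamma$ with $i<j$, join every vertex of $V_i$ to every
vertex of $V_j$ independently with probability $B/n_j$. Call the resulting graph $G$.
Sending $V_i$ to $i$ is a homomorphism from $G$ to $\Gamma$, so $G$ has no odd cycle of
length at most $2r+1$.

\begin{claim}\label{cl:random}
With probability tending to one, the following hold.
\begin{enumerate}[(i)]
\item For every edge $ij$ of $\Gamma$, there is an edge between any $\delta n_i$ or more
vertices of $V_i$ and any $\delta n_j$ or more vertices of $V_j$.
\item For every $i\in\{2,\dots,k\}$, each set $Y\subseteq V_1\cup\dots\cup V_{i-1}$ with
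$|Y|\le rkn_i$ spans at most $(1+\gamma)|Y|$ edges.
\end{enumerate}
\end{claim}
\begin{proof}
For an edge $ij$ with $i<j$, property (i) fails with probability at most
$2^{n_i+n_j}e^{-\delta^2Bn_i}\le(4/e^2)^{n_i}=o(1)$.

For (ii), each pair in $V_1\cup\dots\cup V_{i-1}$ is an edge with probability at most
$q:=B/n_{i-1}$. Let $1\le y\le rkn_i$ and $m:=\lceil(1+\gamma)y\rceil$. For large $N$ we have
$eyq<1$. So the expected number of sets of size $y$ spanning at least $m$ edges is at most
\[
\binom{kN}{y}\binom{y^2}{m}q^m\le\left(\frac{ekN}{y}\,(eyq)^{1+\gamma}\right)^y.
\]
Uniformly in $y$, the base of this power is
\[
O\big(Nn_i^\gamma\, n_{i-1}^{-1-\gamma}\big)=O\big(N^{(1+\gamma)\eta_{i-1}-\gamma\eta_i}\big)=o(1),
\]
because $\gamma\eta_i=4\eta_{i-1}$. Summing over $y$ and $i$ completes the proof.
\end{proof}

Fix a graph $G$ with these two properties. Give each vertex of $V_i$ weight $1/n_i$, so that the
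total weight is $k$. If $I$ is independent in $G$, then by (i) the indices $i$ with
$|I\cap V_i|\ge\delta n_i$ form an independent set of $\Gamma$. Thus $I$ has weight at most
$\alpha(\Gamma)+\delta k\le k/K$, and $\chi_f(G)\ge K$.

Now let $X\subseteq V(G)$ have $n$ vertices, and let $i\in\{1,\dots,k\}$ be least with
$rkn_{i+1}\le n$. We delete vertices of $X$ in three steps.

First, delete all vertices of $X$ in $V_{i+1}\cup\dots\cup V_k$. There are at most
$kn_{i+1}\le\gamma n$ of them.

Next, let $Y:=X\cap(V_1\cup\dots\cup V_{i-1})$. If $i\ge2$, then $n<rkn_i$, so (ii) applies to
every subset of $Y$. A non-bipartite component of $G[Y]$ with $y$ vertices has $y>r$.
It therefore has at most $\gamma y+1\le2\gamma y$ edges outside a spanning tree, and we
delete one end of each. This removes at most $2\gamma n$ vertices and leaves a set
$Y'\subseteq Y$ that induces a bipartite graph.

Finally, consider distances from $X\cap V_i$ in the graph induced by $Y'\cup(X\cap V_i)$.
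For some $j\in\{1,\dots,r\}$, at most $\gamma n$ vertices are at distance exactly $j$;
delete them. The vertices at distance less than $j$ are mapped into the ball of radius $r$
around $i$ in $\Gamma$, so they induce a bipartite graph by Observation~\ref{obs:ball}.
The vertices at distance greater than $j$, including infinite distance, lie in $Y'$.
No edge joins these two groups, so what remains is bipartite.

We deleted at most $4\gamma n\le\eps n$ vertices. The larger side of the remaining graph is
an independent set of size at least $(1-\eps)n/2$, which gives the bound on $\rho(G)$.
\end{proof}

\section{Concluding remarks}\label{sec:outro}

Theorems~\ref{thm:upper} and~\ref{thm:lower} show that the largest chromatic number of an
$O(n^\theta)$-almost bipartite graph of large odd girth jumps from $d+2$ to $d+3$ at the exponent
$\theta=1-1/d$, for each $d\ge2$. At the jump itself, our construction needs a large constant factor.

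\begin{question}
For $d\ge2$, is there $c>0$ such that every $cn^{1-1/d}$-almost bipartite graph is $(d+2)$-colorable?
\end{question}

For $d=1$, Theorem~\ref{thm:lower} shows that four colors are needed once $f$ is a large
multiple of $\log n$. We do not know whether this is the right order of magnitude.

\begin{question}
Is there $c>0$ such that every $(c\log n)$-almost bipartite graph is $3$-colorable?
\end{question}

The proof of Theorem~\ref{thm:hall} deletes a few vertices that may have very large degree,
so it does not extend to deleting edges. This suggests a fractional version of the result of
R\"odl and Lov\'asz.

\begin{question}
For every $\eps>0$, are there $\eps n$-almost bipartite graphs of arbitrarily large
fractional chromatic number?
\end{question}

\end{document}
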